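\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\def\R{{\mathbf R}}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\cL{{\mathcal L}}
\def\cX{{\mathcal X}}
\def\cD{{\mathcal D}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cN{{\mathcal N}}
\def\cK{{\mathcal K}}
\def\cR{{\mathcal R}}
\def\sZ{{\mathsf Z}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

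\title[Wave trains generated by a boundary]{Whitham wave trains generated by a boundary in the zero-dispersion limit of scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the zero-dispersion limit of KdV-type equations on the left half-line in the outflow regime, a case left open by Antonelli, Marcati and Spinolo. The data are smooth, compatible and independent of the dispersion parameter $\eps$. The flux is general, subject to an explicit inequality of Benjamin--Feir type.

A mismatch between the Dirichlet datum and the solution of the conservation law does not produce a boundary layer. The boundary emits a nonlinear wave train with wavelength of order $\eps$, whose amplitude and extent do not depend on $\eps$. We prove that, on a time interval independent of $\eps$, this train obeys an initial-boundary value problem for Whitham's modulation equations, with an error $O(\eps)$ in the uniform norm, phase included. For a strictly convex or concave flux the weak limit does not solve the conservation law, even though no shock has formed.

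The description remains valid, at any amplitude, as long as the modulation is smooth and satisfies spectral stability conditions. We verify these for all cnoidal waves of the KdV equation. The main theorems do not use integrability.
\end{abstract}
\maketitle

\section{Introduction}
This paper describes the oscillations that a boundary creates in the zero-dispersion limit of a scalar conservation law. We study the problem
\begin{equation}\label{eq:KdV}
\left\{\begin{aligned}
&\d_tu^\eps+\d_x[f(u^\eps)]+\eps^2\d_{xxx}u^\eps=0,\qquad (t,x)\in\R_+\times\R_-,\\
&u^\eps|_{t=0}=u_{in},\quad u^\eps|_{x=0}=u_b,\quad \d_xu^\eps|_{x=0}=u_N ,
\end{aligned}\right.
\end{equation}
which needs two boundary conditions, see~\cite{Holmer}. The functions $f,u_{in},u_b,u_N$ are of class $C^\infty$ and do not depend on $\eps$. We assume that
\begin{equation}\label{eq:data}
\begin{gathered}
u_{in}\text{ equals a constant $u_\infty$ near }-\infty,\\
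u_{in}-u_{in}(0),\ \ u_b-u_{in}(0)\ \text{ and }\ u_N\ \text{ vanish to infinite order at }0,
\end{gathered}
\end{equation}
so that the data are compatible at the corner for every $\eps$. On the flux we assume
\begin{equation}\label{eq:BF}
f'>0,\qquad (f'')^2>3f'f'''\qquad\text{on the range of }u_{in}.
\end{equation}
For positive $u_{in}$ this covers the Korteweg--de Vries (KdV) flux $f(u)=3u^2$ and the powers $u^a$ with $1<a<5/2$. It also covers any flux with $f'>0>f'''$. The formal limit of~\eqref{eq:KdV} is
\begin{equation}\label{eq:burg}
\d_tu+\d_x[f(u)]=0,\qquad u|_{t=0}=u_{in}.
\end{equation}
Its characteristics leave the domain, so in general $u(\cdot,0)\neq u_b$.

Antonelli, Marcati and Spinolo~\cite{AMS} treated the outflow problem on the \emph{right} half-line. They proved that the mismatch is absorbed by a stable boundary layer of width $\eps$, outside which $u^\eps$ converges to $u$ while $u$ is smooth. They noted that on $\R_-$ there is no decaying steady profile even for a linear flux, and left this case open. We show that the limit is then of a different kind. The steady profiles are periodic, and the group velocity of the small ones is $-2f'<0$. The oscillations therefore travel into the domain, and~\eqref{eq:burg} has to be replaced by a system of three conservation laws.

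To write this system, we call a triple $Z=(v,m,c)$ a \emph{wave} if the solution of
\begin{equation}\label{eq:profile}
u''+f(u)-cu=m,\qquad u(0)=v,\quad u'(0)=0
\end{equation}
is either periodic, with minimal period $2\pi/k$, or constant, with $k^2:=f'(v)-c>0$. In the second case we speak of a \emph{constant wave}. We write the solution as $U(kx;Z)$, where $k>0$ and $\theta\mapsto U(\theta;Z)$ is even and $2\pi$-periodic. We denote by $\av{\cdot}$ the mean in $\theta$, and set $\mu=F(v)-cv^2/2-mv$, where $F'=f$. \emph{Whitham's modulation equations}~\cite{Whitham} for $Z(t,x)$ are
\begin{equation}\label{eq:Whitham}
\begin{gathered}
\d_tk+\d_x[kc]=0,\qquad \d_t\av{U}+\d_x\av{f(U)}=0,\\
\d_t\av{U^2/2}+\d_x\big[c\av{U^2/2}-\mu\big]=0 .
\end{gathered}
\end{equation}
We supplement them with the conditions
\begin{equation}\label{eq:Wdata}
Z|_{t=0}=(u_{in},f(u_{in}),0),\qquad v|_{x=0}=u_b,\qquad c|_{x=0}=0 .
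\end{equation}
Thus the amplitude is initially zero, and the wave at the boundary is at rest, with a crest or a trough equal to $u_b$. By a \emph{smooth solution} we mean a $C^\infty$ map from $[0,T]\times\,]-\infty,0]$ to the set of waves which solves~\eqref{eq:Whitham}--\eqref{eq:Wdata} and does not depend on $(t,x)$ for $x$ near $-\infty$. Its phase is $\phi(t,x)=\int_0^xk(Z(t,x'))\,dx'$.

Our first result is the following.

\begin{theorem}\label{t:main}
Assume~\eqref{eq:data} and~\eqref{eq:BF}. There are $T,\eps_\ast,K_\ast>0$ and a smooth solution $Z$ of~\eqref{eq:Whitham}--\eqref{eq:Wdata} on $[0,T]$ with the following property. For every $\eps\in\,]0,\eps_\ast]$, problem~\eqref{eq:KdV} has a unique solution with
\begin{equation}\label{eq:class}
u^\eps-u_\infty\in L^\infty(0,T;H^3(\R_-))\cap W^{1,\infty}(0,T;L^2(\R_-)),
\end{equation}
and the remainder $R^\eps(t,x):=u^\eps(t,x)-U\big(\phi(t,x)/\eps;Z(t,x)\big)$ satisfies
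\begin{equation}\label{eq:main}
|R^\eps|+\eps|\d_xR^\eps|\le K_\ast\eps\qquad\text{on }[0,T]\times\R_- .
\end{equation}
\end{theorem}

The estimate is uniform across the edge of the oscillatory region. It has the following consequence, where we take $T$ below the breaking time of~\eqref{eq:burg}.

\begin{corollary}\label{c:weak}
For every continuous $\Psi$, we have $\Psi(u^\eps)\rightharpoonup\av{\Psi(U)}$ weakly$^\ast$ in $L^\infty$. If $u_b\not\equiv u(\cdot,0)$ on $[0,T]$, then no sequence $u^{\eps_j}$ with $\eps_j\to0$ converges in $L^1_{\rm loc}$. If moreover $f''\ne0$ on the range of $U$, then the weak limit $\av U$ is not a distributional solution of the conservation law.
\end{corollary}

This happens, for instance, for the KdV equation with $u_{in}\equiv1$ and $u_b=1+e^{-1/t}$, although the solution of~\eqref{eq:burg} is constant.

Our second result says how long~\eqref{eq:main} persists. It involves the eigenvalue problem for the linearization about a wave $Z$, in the frame moving with speed $c$. With $q=f'(U)-c$, we write this problem as
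\begin{equation}\label{eq:G}
\d_\theta W=GW,\qquad G=\frac1k\begin{pmatrix}0&1&0\\-q&0&1\\-\lambda&0&0\end{pmatrix},
\end{equation}
and we denote by $N(Z,\lambda)$ its monodromy matrix over $[0,2\pi]$. For $\re\lambda>0$, let $E(Z,\lambda)$ be the space of the values $W(0)$ of the solutions that vanish at $-\infty$.

\begin{definition}\label{d:stable}
A wave $Z$ is \emph{stable} if (S1) and (S2) below hold. It is \emph{boundary stable} if (S3) holds as well.
\begin{itemize}
\item[(S1)] If $Z$ is not constant, then~\eqref{eq:Whitham} has three distinct real characteristic speeds at $Z$, two below $c$ and one above. If $Z$ is constant, then $f''(v)^2>3k^2f'''(v)$.
\item[(S2)] For $\re\lambda>0$, the matrix $N$ has no eigenvalue of modulus one. For $\lambda\in i\R\setminus\{0\}$, every eigenvalue $\varrho$ of modulus one has multiplicity at most two, and $\d_\lambda\det(N-\varrho)\neq0$ (with $\varrho$ held fixed).
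\item[(S3)] We have $(0,0,1)\notin E(Z,\lambda)$ for $\re\lambda\ge0$, $\lambda\ne0$. If $Z$ is not constant, the vector $\d_m$ is not in the span of the two slower characteristic directions of~\eqref{eq:Whitham}.
\end{itemize}
\end{definition}
On the imaginary axis $E$ is defined by continuity, see Lemma~\ref{l:mid}. Condition (S2) is a nondegenerate form of spectral stability, and (S3) is the uniform Lopatinskii condition.

\begin{theorem}\label{t:large}
Assume~\eqref{eq:data}. Let $Z$ be a smooth solution of~\eqref{eq:Whitham}--\eqref{eq:Wdata} on $[0,T_0]$ such that every $Z(t,x)$ is stable and every $Z(t,0)$ is boundary stable. Then the conclusion of Theorem~\ref{t:main} holds for this $Z$ and every $T<T_0$.
\end{theorem}

\begin{proposition}\label{p:KdV}
If $f(u)=3u^2$, every wave is boundary stable. Hence, for the KdV equation, \eqref{eq:main} holds up to the lifespan of the smooth solution of~\eqref{eq:Whitham}--\eqref{eq:Wdata}, whatever its amplitude.
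\end{proposition}

We now compare these results with earlier work. The closest is that of Marchant and Smyth~\cite{MS}, who used cnoidal waves and undular bores to build formal approximate solutions of the KdV equation on the negative quarter-plane; see also~\cite{LS}. The idea that such a boundary can emit a modulated wave train goes back to them. On the whole line, the oscillatory zero-dispersion limit of the KdV equation is known through inverse scattering~\cite{LL,Venakides,DVZ}, and integrable methods have been applied on the half-line in~\cite{FK,MQ}. For general fluxes, the limit on the line was studied before oscillations appear~\cite{MR}. Whitham's equations have been justified at the spectral level~\cite{JZ,BNR}, at the linear level for KdV~\cite{Rodrigues}, and at the nonlinear level for modulations of plane waves of the Schr\"odinger equation~\cite{DS,BKZ}. The introduction of~\cite{BMR} discusses the lack of a rigorous theory for nonintegrable equations. We know of no earlier theorem for a nonintegrable KdV-type equation that describes, on a fixed time interval, oscillations of order one arising from smooth data independent of $\eps$.

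The proof has to overcome two obstacles. First, the amplitude vanishes on part of the domain, and there~\eqref{eq:Whitham} loses strict hyperbolicity: in the usual variables it has a Jordan block~\cite{BMR}. We take the phase as the space variable and keep the position along the orbit of~\eqref{eq:profile} as an unknown. This gives a system which is smooth and symmetrizable down to zero amplitude, in analogy with Grenier's use of a complex amplitude for the Schr\"odinger equation~\cite{Grenier}.

Second, the linearized energy used in~\cite{AMS} is indefinite when $f'>0$, and the $L^2$ estimate loses a factor $e^{Ct/\eps}$. We use Kreiss symmetrizers~\cite{Kreiss} instead, separating low, bounded and high frequencies as M\'etivier and Zumbrun~\cite{MZ} do for viscous layers. The main point is the treatment of low frequencies. We add to the unknowns the time integrals of the linearized fluxes of mass and momentum. The enlarged system has trivial monodromy at $\lambda=0$, and it has a symmetrizer that is Lipschitz continuous jointly in the frequency and the amplitude. That Lipschitz regularity suffices is an idea we take from~\cite{Metivier}.

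\begin{remark}
The second inequality in~\eqref{eq:BF} is the sign condition on the Benjamin--Feir index, compare~\cite{BMR}. If it is reversed at $u_{in}(0)$, then by~\eqref{eq:split} below the system~\eqref{eq:Whitham} has nonreal speeds at all nearby nonconstant waves. We prove nothing in that case. Nor do we treat incompatible data, or times after the modulation has become singular.
\end{remark}

\subsection*{Paper outline}
Section~\ref{s:mod} studies the modulation equations, and \S\ref{s:wkb} builds an approximate solution. We construct the symmetrizers in \S\ref{s:sym} and use them in \S\ref{s:stab} to prove the linear stability estimate. Section~\ref{s:wp} solves~\eqref{eq:KdV} and completes the proofs. The appendices contain the small-amplitude computation, a wave-packet lemma and the proof of Proposition~\ref{p:KdV}.

\subsection*{Notation}
We set $\R_-=\,]-\infty,0[$ and $e_3=(0,0,1)$. For a matrix, $\re S=(S+S^*)/2$, and if $H$ is Hermitian we write $H[Y]=Y^*HY$. The positive constants $C$ and $c_0$, and those implicit in $O(\cdot)$, do not depend on $\eps$ and may change from line to line. We put $D=H^3(\R_-)\cap H^2_0(\R_-)$, and we call a function \emph{regular} if it belongs to $L^\infty_tD\cap W^{1,\infty}_tL^2_x$.

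\section{Preliminary results on the modulation equations}\label{s:mod}
Let $\mathcal O$ be the set of the points $V=(u,p,m,c)\in\R^4$ such that $(u,p)$ lies on the phase-plane orbit of a wave with parameters $m,c$. We identify the waves with the points of $\mathcal O$ where $p=0$. The set $\mathcal O$ is open and the function $\cL:=1/k$ is smooth on it. Away from the equilibria this follows from the implicit function theorem, and near them from~\eqref{eq:period}. We define
\[
g=m+cu-f(u),\quad \cX_0=(p,g,0,0),\quad \cD_0=(0,0,-u,1),\quad \cX=\cL\cX_0,\quad\cD=\cL\cD_0 .
\]
The flow $\Phi_\theta$ of $\cX$ is $2\pi$-periodic, and the first component of $\Phi_\theta(Z)$ is $U(\theta;Z)$. The flow preserves $c$, $m$, $\cL$ and $\mu=p^2/2+F(u)-cu^2/2-mu$. The reflection $\cR:p\mapsto-p$ satisfies $\cR\Phi_\theta=\Phi_{-\theta}\cR$.

Consider a change of variables $x=X(t,y)$, and put $\ell=\d_yX$, $c=\d_tX$, $p=\eps\d_xu$ and $m=f(u)-cu+\eps^2\d_{xx}u$. Then the equation in~\eqref{eq:KdV} becomes
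\begin{equation}\label{eq:lift}
\eps\d_yV=\ell\,\cX_0(V)+\eps\d_t[\ell\,\cD_0(V)].
\end{equation}
If we choose $\ell=\cL(V)$ and write $V=\Phi_{y/\eps}(\sZ)$, we obtain $\d_y\sZ=B(\sZ,y/\eps)\d_t\sZ$, where
\[
B(\cdot,\theta)=(\Phi_\theta')^{-1}\,(\cD'\circ\Phi_\theta)\,\Phi_\theta'
\]
and primes denote Jacobian matrices. The mean $\bar B=\av B$ is a field of endomorphisms that is invariant under $\Phi_\theta$ and $\cR$. At a wave it commutes with $\cR$. It therefore splits as $\bar B=\cA\oplus b_0$, where the $3\times3$ matrix $\cA$ acts on $\{p=0\}$ and the scalar $b_0$ acts on the $p$-axis.

Let $Z$ be a smooth solution of~\eqref{eq:Whitham}--\eqref{eq:Wdata}. Then $\d_t\phi=-kc$, so the inverse $x=X_0(t,y)$ of $y=\phi(t,x)$ satisfies $\d_yX_0=\cL(Z)$ and $\d_tX_0=c$. From now on we regard $Z$ as a function of $(t,y)$. Since $\av{f(U)}=m+c\av U$, system~\eqref{eq:Whitham} reads
\begin{equation}\label{eq:Wy}
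\d_yc=\d_t\cL,\qquad \d_ym=-\d_t[\cL\av U],\qquad \d_y\mu=\d_t[\cL\av{U^2/2}].
\end{equation}
For smooth maps, this is equivalent to
\begin{equation}\label{eq:A}
\d_yZ=\cA(Z)\d_tZ .
\end{equation}
Indeed, $dc\,\cD'=d\cL$, $dm\,\cD'=-d(\cL u)$ and $d\mu\,\cD'=d(\cL u^2/2)$. After averaging, these identities show that~\eqref{eq:Wy} is the result of applying $dc,dm,d\mu$ to~\eqref{eq:A}. At a nonconstant wave these three forms are independent on $\{p=0\}$. In the interior of the set where $Z(t,y)$ is a constant wave, both sides of~\eqref{eq:A} are tangent to the surface of equilibria, by the invariance of $\bar B$, and $(m,c)$ are coordinates on that surface. The remaining points are handled by continuity. An eigenvalue $b$ of $\cA$ corresponds to the characteristic speed $c-\cL/b$ of~\eqref{eq:Whitham}.

The next lemma is proved in Appendix~\ref{a:small}.

\begin{lemma}\label{l:small}
Near a constant wave satisfying {\rm(S1)} there are smooth coordinates $(z,m,c)$ on the set of waves, with $z=0$ describing the constant ones, and a smooth basis of $\R^4$ in which
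\[
\bar B=b_-\oplus\left[\frac{1}{2k_\ast^3}I+\begin{pmatrix}0&0&\beta z\\0&0&0\\ \beta z&0&0\end{pmatrix}+z^2\,\mathsf D\right].
\]
Here $k_\ast=k|_{z=0}$, the functions $b_-<0$ and $\beta\ne0$ are smooth, and $\mathsf D$ is smooth and diagonal. At $z=0$ we have $b_0=1/(2k_\ast^3)$, the form $dm+v\,dc$ is a left eigenvector for $b_-$, and in the same basis
\[
\cX'=0\oplus J,\qquad J=\begin{pmatrix}0&-1&0\\1&0&0\\0&0&0\end{pmatrix}.
\]
\end{lemma}

In particular, (S1) is an open condition. Where it holds, $\cA$ has one negative and two positive eigenvalues, and locally it is symmetric for a smooth scalar product.

\begin{lemma}\label{l:lop}
Let $Z$ satisfy {\rm(S1)}, and let $l_-$, $r_-$ be left and right eigenvectors of $\cA$ for the negative eigenvalue. If $Z$ is constant, or satisfies the second part of {\rm(S3)}, then
\begin{equation}\label{eq:lop}
l_-(\d_m)\neq0,\qquad (dm+v\,dc)(r_-)\neq0 .
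\end{equation}
\end{lemma}
\begin{proof}
For a constant wave we can take $l_-=dm+v\,dc$, and both claims follow. Otherwise the first claim is the assumption. The action $\Theta(\mu,m,c)=\frac1{2\pi}\oint p\,du$ has gradient $\cL\,(1,\av U,\av{U^2/2})$. Consider the nondegenerate symmetric form $\Sigma=dc\otimes d\mu+d\mu\otimes dc-dm\otimes dm$. By~\eqref{eq:Wy}, $\Sigma(\cA\,\cdot,\cdot)$ is the Hessian of $\Theta$, so it is symmetric. We can therefore take $l_-=\Sigma(r_-,\cdot)$. Since $d\mu(\d_m)=-v$, we get $l_-(\d_m)=-(dm+v\,dc)(r_-)$.
\end{proof}

We use the following classical result~\cite{RM,Gues}. \emph{Consider a smoothly symmetrizable hyperbolic system on a half-line, with noncharacteristic boundary and maximal strictly dissipative boundary conditions. If the data are smooth, constant at infinity and compatible to all orders, there is a unique smooth solution, and it has finite speed of propagation. The solution exists on the whole time interval if the system is linear, and for a positive time if it is quasilinear.}

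This applies to~\eqref{eq:A} with $v$ and $c$ prescribed at $y=0$, provided (S1) holds everywhere and~\eqref{eq:lop} holds at the boundary. To see it, patch the local scalar products into a smooth $H_1>0$ with $H_1\cA$ symmetric. Let $\Pi_\pm$ be the spectral projections for the positive and the negative eigenvalues, and put
\begin{equation}\label{eq:HC}
H=H_1(\Pi_+-C\,\Pi_-).
\end{equation}
Then $H$ is symmetric with one negative direction, and $H\cA>0$. Moreover $H[\d_m]<0$ for large $C$, because $\Pi_-\d_m\ne0$. Thus $H\cA\,\d_tZ=H\d_yZ$ is of the required form.

\section{Construction of the approximate solution}\label{s:wkb}
In this section and in \S\ref{s:stab} we work under the hypotheses of Theorem~\ref{t:large}.

\begin{proposition}\label{p:wkb}
For every $n\geq1$ and all small $\eps$ there are a smooth function $u_a$ and a smooth change of variables $x=X(t,y)$ of $[0,T_0]\times\,]-\infty,0]$ with the following properties.
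\begin{itemize}
\item[(i)] The function $u_a$ satisfies the boundary conditions in~\eqref{eq:KdV}. It equals $u_\infty$ for $x\le-L$, where $L$ does not depend on $\eps$.
\item[(ii)] The residual $r=\d_tu_a+\d_x[f(u_a)]+\eps^2\d_{xxx}u_a$ satisfies $\|r\|_{C^1}\le C\eps^n$, and $\|u_a(0)-u_{in}\|_{H^3}\le C\eps^n$.
\item[(iii)] As functions of $(t,y)$, the quantities $u_a$, $\eps\d_xu_a$, $\eps^2\d_{xx}u_a$, $\d_yX$, $\d_tX$ differ by $O(\eps)$ from the values of $u,p,g,\cL,c$ at $\Phi_{y/\eps}(Z(t,y))$. The same holds for all their $t$-derivatives at fixed $y$.
\item[(iv)] We have $X=X_0+O(\eps^2)$.
\end{itemize}
\end{proposition}

\begin{proof}
In the first three steps all identities are between formal power series in $\eps$.

\noindent{\bf Step 1: the initial data.}
Extend $u_{in}$ to $x>0$ by a constant. For small $t$, the Cauchy problem on $\R$ has a formal solution $u^\sharp=\sum\eps^{2j}u_j$ with $u^\sharp(0)=u_{in}$. The term $u_0$ solves the conservation law, and the others solve linear transport equations. We associate with it a phase $\phi^\sharp$, with $\phi^\sharp(0,x)=\int_0^x\sqrt{f'(u_{in})}$, by requiring
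\[
\d_x\phi^\sharp=1/\cL(V^\sharp),\qquad V^\sharp=\big(u^\sharp,\ \eps\d_xu^\sharp,\ f(u^\sharp)-c^\sharp u^\sharp+\eps^2\d_{xx}u^\sharp,\ c^\sharp\big),
\]
where $c^\sharp=-\d_t\phi^\sharp/\d_x\phi^\sharp$. At order zero this is the eikonal equation $\d_t\phi+f'(u_0)\d_x\phi=(\d_x\phi)^3$. At higher orders it is a sequence of linear transport equations. As $\cL$ is even in $p$, the series $\phi^\sharp$ is even in $\eps$.

In the variables $(t,y=\phi^\sharp)$ the series $V^\sharp$ solves~\eqref{eq:lift} with $\ell=\cL$. At $t=0$ its leading term is $Z(0,\cdot)$, its first component is $u_{in}(X_0(0,y))$, and $\cL(V^\sharp)=\d_yX_0(0,y)$. By~\eqref{eq:data}, $V^\sharp-Z(0,0)$ vanishes to infinite order at $(t,y)=(0,0)$.

\noindent{\bf Step 2: the correctors.}
We look for a solution of~\eqref{eq:lift} of the form
\[
V=\Phi_\theta(\sZ),\qquad \sZ=Z+\sum_{j\ge1}\eps^j\sZ_j(t,y,\theta),\qquad \theta=y/\eps,\qquad \ell=(1+\eps\alpha)\cL(\sZ),
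\]
with $\sZ_j$ periodic in $\theta$. We take $\alpha=\kappa_0\,g(Z)\,\d_t\sZ^{p}$, where $\sZ^p$ is the $p$-component of $\sZ$ and $\kappa_0$ is a constant. Note that $\alpha=O(\eps)$. The equation becomes
\begin{equation}\label{eq:hier}
\eps^{-1}\d_\theta\sZ+\d_y\sZ=B(\sZ,\theta)\d_t\sZ+\alpha\cX(\sZ)+\eps(\Phi_\theta')^{-1}\d_t[\alpha\cD(V)].
\end{equation}
At $\theta=0$ we prescribe $\sZ=V^\sharp$ for $t=0$, and $(u,p,c)=(u_b,\eps u_N,0)$ for $y=0$.

The terms of order $\eps^j$ in~\eqref{eq:hier} determine $\sZ_{j+1}-\sZ_{j+1}|_{\theta=0}$, provided their mean vanishes. For $j=0$ this condition is~\eqref{eq:A}. For $j\geq1$ it is a linear system for $\bar\sZ_j=\sZ_j|_{\theta=0}$, with a source given by the previous orders. Since $\cX(Z)=(0,\cL g,0,0)$, its principal part is
\[
\d_y\bar\sZ_j=\big[\cA\oplus(b_0+\kappa_0\cL g^2)\big](Z)\,\d_t\bar\sZ_j .
\]
The range of $Z$ is compact, and $b_0>0$ where $g(Z)=0$. We can thus fix $\kappa_0$ so that $b_0+\kappa_0\cL g^2>0$. The $p$-component is then incoming, and the classical result recalled in \S\ref{s:mod} applies.

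To check compatibility, note that $Z$ and the leading term of $V^\sharp$ both solve~\eqref{eq:A}. They therefore have the same Taylor series at $t=0$, and $g(Z)$ vanishes there to infinite order. By induction on $j$, the series $\sZ$ and $\Phi_{-\theta}(V^\sharp)$ have the same Taylor series at $t=0$. Compatibility follows from Step~1 and~\eqref{eq:data}. By finite speed of propagation, all the $\sZ_j$ vanish for $y$ near $-\infty$.

\noindent{\bf Step 3: there is no phase shift.}
The map $\sZ(\eps,\theta)\mapsto\cR\sZ(-\eps,-\theta)$ preserves~\eqref{eq:hier}, the data and the leading term. By uniqueness it fixes $\sZ$. Hence the $c$-component $c_1$ of $\sZ_1$ is odd in $\theta$. On the other hand, the last equation of~\eqref{eq:lift} gives $\d_\theta c_1=\d_t\cL(Z)-\d_yc(Z)=0$. Therefore $c_1=0$.

\noindent{\bf Step 4: truncation.}
We truncate $\sZ$ at a high order $n'$ and define $V=(u,p,m,c)$ and $\ell$ as above. Then~\eqref{eq:lift} holds up to $\eps^{n'}$ times a smooth function of $(t,y,y/\eps,\eps)$, periodic in the third variable and compactly supported in the second. Set
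\[
X(t,y)=X_0(0,y)+\int_0^tc(t',y)\,dt',\qquad u_a(t,X(t,y))=u(t,y).
\]
Then $X(t,0)=0$, and (iv) follows from Step~3. The last equation of~\eqref{eq:lift} gives $\d_yX=\ell+O(\eps^{n'-1})$. The other three give $\eps\d_xu_a=p$, $\eps^2\d_{xx}u_a=g(V)$ and $r=0$, up to errors $O(\eps^{n'-2})$. Each $y$-derivative of an error costs a factor $\eps^{-1}$, and $t$-derivatives cost nothing.

The Dirichlet condition holds exactly. We remove the error in the Neumann condition by subtracting it, multiplied by $x$ and by a fixed cutoff function. For $n'$ large we obtain (i)--(iii).
\end{proof}

\section{Symmetrizers for a frozen wave}\label{s:sym}
Throughout this section $\lambda$ ranges over $\{\re\lambda\ge0\}$, and $\sigma=\im\lambda$. Since $q$ is even, the map $W(\theta)\mapsto\diag(1,-1,1)W(-\theta)$ exchanges the solutions of~\eqref{eq:G} for $\lambda$ and for $-\lambda$. As $q$ is real, it follows that
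\begin{equation}\label{eq:symm}
\text{for $\lambda\in i\R$, the spectrum of $N$ is invariant under $\varrho\mapsto1/\bar\varrho$,}
\end{equation}
with multiplicities.

\subsection{Bounded nonzero frequencies}
The following is Kreiss's construction~\cite{Kreiss} for blocks of size at most two.

\begin{lemma}\label{l:mid}
Let $Z_0$ satisfy {\rm(S2)} and let $\lambda_0\neq0$. Then $E(Z_0,\lambda)$ has a limit as $\lambda\to\lambda_0$. Near $(Z_0,\lambda_0)$ there is a smooth Hermitian matrix $H$ with
\begin{equation}\label{eq:H}
N^*HN-H\ge c_0\re\lambda .
\end{equation}
If $e_3\notin E(Z_0,\lambda_0)$, we can also require $H[e_3]<0$.
\end{lemma}
\begin{proof}
We block-diagonalize $N$ according to the distinct eigenvalues $\varrho_0$ of $N(Z_0,\lambda_0)$, smoothly in $Z$ and holomorphically in $\lambda$, and treat each block.

If $|\varrho_0|\neq1$, we take a solution of the Lyapunov equation $N^*HN-H=I$. It is positive for $|\varrho_0|>1$ and negative for $|\varrho_0|<1$.

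If $|\varrho_0|=1$ and the block is a scalar $\varrho$, then $|\varrho|=1$ for imaginary $\lambda$ by~\eqref{eq:symm}, and $\d_\lambda\varrho\ne0$. Hence $|\varrho|^2-1$ is $\re\lambda$ times a nonvanishing function, and we let $H$ be the sign of that function. In both cases so far, the block lies in $E$ if $H>0$, and contributes nothing to $E$ if $H<0$.

Let $|\varrho_0|=1$ be double, and write the block as $\varrho_0e^{iP}$, with $P$ nilpotent at the base point. By (S2), $\d_\lambda\det P\neq0$, so $P\ne0$ there. In a suitable basis, therefore,
\[
P=a_1I+\begin{pmatrix}0&1\\a_2&0\end{pmatrix},
\]
with $a_1=a_2=0$ and $\d_\lambda a_2\neq0$ at the base point. By~\eqref{eq:symm}, $a_1$ and $a_2$ are real for imaginary $\lambda$. Thus $\im a_j=\tilde a_j\re\lambda$ with $\tilde a_j$ smooth and $\tilde a_2\neq0$. For $\re\lambda>0$ the eigenvalues $a_1\pm\sqrt{a_2}$ lie on opposite sides of the real axis. The contribution of the block to $E$ is then an eigenline, which tends to $\{\zeta_2=0\}$ in the coordinates $(\zeta_1,\zeta_2)$ of this basis. Set
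\[
H[\zeta]=-\tilde a_2\re(\zeta_1\bar\zeta_2)-K_1\big(|\zeta_2|^2+\re a_2\,|\zeta_1|^2\big)+K_2\re\lambda\,\im(\zeta_1\bar\zeta_2).
\]
The derivative of $H[\zeta]$ along the flow $\zeta'=iP\zeta$ equals $\re\lambda$ times
\[
\tilde a_2^2|\zeta_1|^2+2K_1\tilde a_2\re(\zeta_1\bar\zeta_2)+K_2\big(|\zeta_2|^2-\re a_2\,|\zeta_1|^2\big)-2\tilde a_1H[\zeta].
\]
Given $K_1$, this form is positive definite at the base point if $K_2$ is large. Integrating over a unit time gives~\eqref{eq:H}. Also, $H$ is negative on any given vector with $\zeta_2\neq0$ if $K_1$ is large.

Finally, if $e_3\notin E$, then in some block the component of $e_3$ is not in $E$. We can make $H$ negative on that component, and we multiply $H$ on this block by a large constant.
\end{proof}

\subsection{Low frequencies}
Along the orbit $\Phi_\theta(Z)$ we consider the $4\times4$ system
\[
\d_\theta Y=AY,\qquad A=(-\cX'+\lambda\cD')^T,
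\]
and we call $M(Z,\lambda)$ its monodromy matrix. Explicitly,
\begin{equation}\label{eq:aug}
\begin{gathered}
AY=\cL\,\big(qY_2-\lambda Y_3,\,-Y_1,\,-Y_2,\,-uY_2\big)-(\cC Y)\nabla\cL,\\
\cC Y:=(\cX_0-\lambda\cD_0)\cdot Y=pY_1+gY_2+\lambda uY_3-\lambda Y_4 .
\end{gathered}
\end{equation}
From $\d_\theta(u,p,g)=\cL\,(p,g,-qp)$ and $\cX_0\cdot\nabla\cL=0$ we find
\[
\d_\theta(\cC Y)=\lambda(\cD_0\cdot\nabla\cL)\,\cC Y .
\]
So $\ker\cC$ is invariant. For $\lambda\ne0$, the map $Y\mapsto(Y_2,-Y_1,\lambda Y_3)$ identifies the system on $\ker\cC$ with~\eqref{eq:G}. At $\theta=0$ it sends
\[
Y_b:=(0,0,1,v)\in\ker\cC
\]
to $\lambda e_3$. The eigenvalues of $M$ are those of $N$ together with $\exp(2\pi\lambda\av{\cD_0\cdot\nabla\cL})$. Hence~\eqref{eq:symm} also holds for $M$.

For $\lambda=0$ the fundamental matrix is $(\Phi_\theta')^{-T}$. Therefore $M(Z,0)=I$ and $\d_\lambda M(Z,0)=2\pi\bar B^T$. For small $\lambda$ we can then write
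\begin{equation}\label{eq:cB}
M=\exp(2\pi\lambda\cB),\qquad \cB\text{ smooth},\qquad \cB(Z,0)=\bar B(Z)^T .
\end{equation}
The spectrum of $\cB(Z,i\sigma)$ is invariant under complex conjugation.

\begin{lemma}\label{l:low}
Let $Z_0$ satisfy {\rm(S1)}. Near $(Z_0,0)$ there is a Lipschitz continuous family of Hermitian forms $H$ with $M^*HM-H\geq c_0\re\lambda$. The forms are defined on $\mathbf C^4$ if $Z_0$ is constant, and on $\ker\cC|_{\theta=0}$ otherwise. For small $\sigma\ne0$ the eigenvalues of $N(Z,i\sigma)$ are simple. If~\eqref{eq:lop} holds at $Z_0$, we can require $H[Y_b]<0$.
\end{lemma}
\begin{proof}
We first find a Lipschitz form $H_1(Z,\sigma)>0$ for which $\cB(Z,i\sigma)$ is self-adjoint.

\noindent{\bf Step 1: nonconstant $Z_0$.}
Here $g(Z)\ne0$, so $(Y_1,Y_3,Y_4)$ are coordinates on $\ker\cC|_{\theta=0}$. The restriction of $\cB$ to this space equals $\cA^T$ at $\lambda=0$. For $\lambda=i\sigma$ small its eigenvalues are simple, and they are real by~\eqref{eq:symm}. We take $H_1=\sum_j\Pi_j^*\Pi_j$, where the $\Pi_j$ are the eigenprojections.

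\noindent{\bf Step 2: constant $Z_0$.}
We start from the basis dual to that of Lemma~\ref{l:small}. After a smooth change of basis, equal to the identity at $\sigma=0$, the matrix $\cB(Z,i\sigma)$ splits into a negative scalar and a $3\times3$ block $\cB_+$.

At $z=0$ the matrix $A$ does not depend on $\theta$. Moreover $\cD_0$ is tangent to the equilibria, so $\cD_0\cdot\nabla\cL=\d_c(f'(v)-c)^{-1/2}=1/(2k_\ast^3)$. The eigenvalues of $A$ are thus $\lambda/(2k_\ast^3)$ and the roots of
\begin{equation}\label{eq:cubic}
\nu^3+\nu=-\lambda/k_\ast^3 .
\end{equation}
One root is $-\lambda/k_\ast^3+O(\lambda^3)$, and the others are
\[
\nu_\pm=\pm i+\frac{\lambda}{2k_\ast^3}\pm i\beta'\lambda^2+O(\lambda^3),\qquad\beta':=\frac{3}{8k_\ast^6}.
\]
The eigenprojections $P_\pm(\lambda)$ of $\nu_\pm$ are smooth, and $iP_+(0)-iP_-(0)=-\cX'^T=0\oplus J$. On their ranges $\cB$ equals $(\nu_\pm\mp i)/\lambda$. It follows that $\cB_+=I/(2k_\ast^3)+i\sigma\beta'J+O(\sigma^2)$ at $z=0$. Combining this with Lemma~\ref{l:small}, we get
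\begin{equation}\label{eq:cone}
\cB_+=\frac{1}{2k_\ast^3}I+\begin{pmatrix}0&-i\beta'\sigma&\beta z\\ i\beta'\sigma&0&0\\ \beta z&0&0\end{pmatrix}+O(z^2+\sigma^2).
\end{equation}
The displayed matrix is Hermitian, with eigenvalues $0$ and $\pm(\beta^2z^2+\beta'^2\sigma^2)^{1/2}$.

Write $z+i\sigma=\rho e^{i\varphi}$. The matrix $\rho^{-1}(\cB_+-I/(2k_\ast^3))$ is smooth in $(\rho,\varphi,m,c)$ up to $\rho=0$. There it is Hermitian with simple eigenvalues. For small $\rho$ its eigenvalues stay simple, and they are real by the conjugation symmetry. Its eigenprojections give a symmetrizer $\sum_j\Pi_j^*\Pi_j$ which is smooth in the polar coordinates and equals $I$ at $\rho=0$. Such a function is Lipschitz in $(z,\sigma,m,c)$. We complete it by $1$ on the scalar block.

\noindent{\bf Step 3: conclusion.}
We define $H(Z,\sigma)$ by~\eqref{eq:HC}, now with the spectral projections of $\cB(Z,i\sigma)$. Since $H\cB$ is Hermitian, $M^*HM-H$ vanishes for $\re\lambda=0$. Its derivative with respect to $\re\lambda$ is $2\re(M^*H\d_\lambda M)$. This is continuous and equals $4\pi H\cB>0$ at the base point, which proves the inequality. The second condition in~\eqref{eq:lop} says that $\Pi_-Y_b\neq0$, so $H[Y_b]<0$ for large $C$.
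\end{proof}

\subsection{High frequencies}
In the sectors $|\arg\lambda\mp\pi/2|<\pi/4$, let $\omega_1,\omega_2,\omega_3$ be the cube roots of $-\lambda$. We label them so that $\omega_1$ is imaginary when $\lambda$ is, and $\re\omega_2>0>\re\omega_3$. Let $P_0$ be the matrix with columns $(\omega_j^{-2},\omega_j^{-1},1)$. Note that $P_0^{-1}e_3=(1,1,1)/3$.

\begin{lemma}\label{l:high}
Let $Z$ range over a compact set of waves, and let $|\lambda|$ be large in these sectors. There is a periodic change of basis $P=P_0(I+O(|\lambda|^{-1/3}))$ which reduces~\eqref{eq:G} to a diagonal system with constant entries $\nu_j=\cL\omega_j+O(|\lambda|^{-1/3})$. The remainders are holomorphic in $\lambda$, and their bounds hold for all derivatives in $(\theta,Z)$. If $\re\lambda$ stays bounded, then $\re\d_\lambda\nu_1>0$, and $\re\nu_1=0$ for imaginary $\lambda$.
\end{lemma}
\begin{proof}
We have $P_0^{-1}GP_0=\cL\Omega+G_1$, with $\Omega=\diag(\omega_j)$ and $G_1=O(|\lambda|^{-1/3})$. The real parts of the $\omega_j$ are separated by $c_0|\lambda|^{1/3}$. On periodic off-diagonal matrices, the operator $\d_\theta-\cL[\Omega,\cdot\,]$ therefore has an inverse of norm $O(|\lambda|^{-1/3})$. By the contraction principle we solve
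\[
\d_\theta Q-\cL[\Omega,Q]=G_1(I+Q)-(I+Q)G_2,\qquad G_2:=\diag\big(G_1(I+Q)\big).
\]
We obtain the bounds on the derivatives by differentiating this equation. The matrix $P_0(I+Q)$ reduces the system to $\cL\Omega+G_2$. The further factor $\exp\int_0^\theta(G_2-\av{G_2})$ makes it constant.

By~\eqref{eq:symm}, $\re\nu_1=0$ for imaginary $\lambda$. Cauchy's estimate gives $\d_\lambda\nu_1=-\cL/(3\omega_1^2)+O(|\lambda|^{-4/3})$, whose real part is positive.
\end{proof}

\subsection{Consequences}
\begin{lemma}\label{l:open}
A constant wave satisfying {\rm(S1)} is boundary stable. The stable waves form an open set, and so do the boundary stable ones.
\end{lemma}
\begin{proof}
For a constant wave the eigenvalues of $N$ are $e^{2\pi\nu_j}$, where the $\nu_j$ solve~\eqref{eq:cubic}. No root is imaginary if $\re\lambda>0$, and no root is triple. Suppose $\nu_1-\nu_2=in$ with $n$ a nonzero integer. Then $3\nu_3^2=n^2-4$, so $\nu_3$ is real or equal to $\pm i$, and $\lambda$ is real. For $\lambda\in i\R\setminus\{0\}$, distinct roots thus give distinct eigenvalues. Near a root, $\det(N-e^{2\pi\nu})$ is then a nonvanishing multiple of $\nu^3+\nu+\lambda/k_\ast^3$. This proves (S2). Since $\det N=1$, the space $E$ is a proper $G$-invariant subspace. The vector $e_3$ is cyclic for $G$, so (S3) holds.

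We turn to openness. Condition (S1) and~\eqref{eq:lop} are open. A solution of~\eqref{eq:G} with a multiplier of modulus one has a first component $w$ satisfying
\[
\re\lambda\int|w|^2\,d\theta=-\frac k2\int\d_\theta q\,|w|^2\,d\theta
\]
over a period. The same identity holds over $\R_-$ for a decaying solution with $W(0)=e_3$. So only bounded $\re\lambda$ matters. For large $|\sigma|$, (S2) and (S3) follow from Lemma~\ref{l:high}, as $E$ is spanned by the first two columns of $P(0)$.

We cover the remaining compact set of frequencies by the neighborhoods of Lemmas~\ref{l:mid} and~\ref{l:low}. For nearby waves and $\lambda\neq0$ they give a form satisfying~\eqref{eq:H}, with a constant that is locally uniform in $\lambda$. For $\re\lambda>0$ this excludes eigenvalues of modulus one. It also gives $H\ge0$ on $E$, because $H[N^{-j}W]$ decreases to $0$. Hence $H[e_3]<0$ implies $e_3\notin E$, also in the limit $\re\lambda\to0$.

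The second part of (S2) persists by continuity away from $\lambda=0$. For small $\lambda\in i\R\setminus\{0\}$ the eigenvalues are simple by Lemma~\ref{l:low}. Testing~\eqref{eq:H} on an eigenvector gives $\big||\varrho|^2-1\big|\ge c_0\re\lambda$ near such a point, so $\d_\lambda\varrho\ne0$.
\end{proof}

We set $\Lambda=(1+\sigma^2)^{1/6}$, $\Delta=\diag(\Lambda^2,\Lambda,1)$ and $\tilde G=\Delta G\Delta^{-1}$. For bounded $\re\lambda$, the matrix $\tilde G$ is a symbol of order $1/3$ in $\sigma$.

\begin{proposition}\label{p:sym}
Let $\cK$ be a compact set of stable waves, let $\cK_b\subset\cK$ be a compact set of boundary stable waves, and let $\Gamma_\ast>0$. There are $\delta,c_0>0$, Hermitian matrices $S_0,S_1$ and a vector $\xi$, depending on $Z$ near $\cK$, on $\lambda$ with $0\le\re\lambda\le\Gamma_\ast$, and periodically on $\theta$, with the following properties.
\begin{itemize}
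\item[(a)] For $|\lambda|\le2\delta$, the functions $S_0$, $\d_\theta S_0$ and $\xi$ are bounded and uniformly Lipschitz in $(Z,\lambda)$, and
\[
\d_\theta S_0+2\re(S_0A+\xi\cC)\ge c_0\re\lambda .
\]
\item[(b)] For $|\lambda|\geq\delta$, the functions $S_1$ and $\d_\theta S_1$ are symbols of order $0$ in $\sigma$, uniformly with all derivatives in $Z$ and $\re\lambda$, and
\[
\d_\theta S_1+2\re(S_1\tilde G)+2\kappa S_1\ge c_0\kappa\qquad\text{if }\ 0\le\kappa\le c_0\min\{1,\re\lambda\}.
\]
\item[(c)] For $\theta=0$ and $Z\in\cK_b$, we have $S_0[Y_b]\le-c_0$ and $S_1[e_3]\le-c_0$.
\end{itemize}
The matrices $S_0$ and $S_1$ are continuous in $\theta$, and smooth on $[0,2\pi]$.
\end{proposition}
\begin{proof}
The inequalities are preserved by partitions of unity in $(Z,\lambda)$, so it suffices to argue locally. Around a wave that is not in $\cK_b$ we use neighborhoods that avoid $\cK_b$.

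Let $H$ be as in Lemma~\ref{l:mid}, and let $\Xi(\theta)$ be the fundamental matrix of~\eqref{eq:G}. For $0\le\theta\le2\pi$ put
\begin{equation}\label{eq:HtoS}
S=(\Xi^*)^{-1}\Big[H+\frac{\theta}{2\pi}(N^*HN-H)\Big]\Xi^{-1}.
\end{equation}
Then $S(0)=S(2\pi)=H$ and $\d_\theta S+2\re(SG)\geq c_0\re\lambda$. The matrix $S_1=\Delta^{-1}S\Delta^{-1}$ satisfies (b), after decreasing $c_0$.

For large $|\sigma|$ the matrix $\tilde P=(\Delta P)^{-1}$ is an elliptic symbol of order $0$, and we take $S_1=\tilde P^*\diag(1,1,-3)\tilde P$. The left-hand side in (b) is then
\[
2\tilde P^*\diag\big(\re\nu_1+\kappa,\ \re\nu_2+\kappa,\ -3\re\nu_3-3\kappa\big)\tilde P\ \geq\ c_0\kappa ,
\]
and $S_1[e_3]=-1/9+o(1)$.

Near $\lambda=0$ we use~\eqref{eq:HtoS} for the system~\eqref{eq:aug}, with the form of Lemma~\ref{l:low}. Near a constant wave this gives (a) with $\xi=0$. Near a nonconstant wave $\cC$ never vanishes, and we obtain a form on the smooth invariant bundle $\ker\cC$. We extend it by means of the orthogonal projection $\Pi=I-\cC^*\cC/|\cC|^2$. The matrix $Q=\d_\theta S_0+2\re(S_0A)-c_0\re\lambda$ then satisfies $\Pi Q\Pi\geq0$. With $\xi=-(I+\Pi)Q\cC^*/(2|\cC|^2)$ we have $Q+2\re(\xi\cC)=\Pi Q\Pi$, which is (a).
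\end{proof}

\section{Proof of the linear stability estimate}\label{s:stab}
We fix $T<T_0$, take $u_a$ from Proposition~\ref{p:wkb}, and set
\[
\mathbf Lw=\d_tw+\d_x[f'(u_a)w]+\eps^2\d_{xxx}w .
\]
The aim of this section is the following estimate, whose loss is only a power of $\eps$.

\begin{proposition}\label{p:lin}
Let $\eps$ be small and $T^\ast\le T$. Let $w$ be a regular solution of $\mathbf Lw+\d_x[bw]=h$ on $[0,T^\ast]$, where $|b|+|\d_xb|\le\eps^3$. Then
\[
\sup_{t\le T^\ast}\|w(t)\|_{L^2}\le C\eps^{-2}\big(\|w(0)\|_{L^2}+\|h\|_{L^2([0,T^\ast]\times\R_-)}\big),
\]
with $C$ independent of $\eps$, $b$ and $T^\ast$.
\end{proposition}

\subsection{Quantization}
We denote by $\Op$ the semiclassical Weyl quantization in the variable $t$, so that $\Op(i\sigma)=\eps\d_t$. We use the standard calculus for symbols of class $S^s_{1,0}$, see~\cite{Zworski}. We also use the sharp G{\aa}rding inequality for systems~\cite[\S18.6]{Hormander}: if $a\in S^1_{1,0}$ takes values in the nonnegative Hermitian matrices, then $\Op(a)\geq-C\eps$.

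For Lipschitz symbols we use the wave-packet transform
\[
\cF Y(t,\sigma)=2^{-1/2}(\pi\eps)^{-3/4}\int_\R e^{i\sigma(t-s)/\eps-(t-s)^2/(2\eps)}\,Y(s)\,ds .
\]
It is an isometry from $L^2(\R)$ into $L^2(\R^2)$. If $a$ is bounded with all its derivatives, then $\cF^*a\cF=\Op(a)+O(\eps)$, see~\cite[\S2.4]{Lerner}. The following lemma is a simple case of the Wick calculus of~\cite{Lerner}; we prove it in Appendix~\ref{a:wick}.

\begin{lemma}\label{l:wick}
Let $S(t,\sigma)$ be bounded and Lipschitz, with bounded support in $\sigma$. Let either $a=\sigma$ or $a=a(t)\in W^{2,\infty}$. Then
\[
\big|\big(S\,\cF\Op(a)Y-Sa\,\cF Y,\ \cF Y'\big)_{L^2}\big|\le C\eps\|Y\|_{L^2}\|Y'\|_{L^2}.
\]
\end{lemma}

\subsection{A weighted estimate}
We fix $T<T_1<T_2<T_0$. We also fix a smooth function $\Gamma(t)\ge0$, which vanishes for $t\le T$ and is constant for large $t$.

\begin{lemma}\label{l:weight}
There are $K,\gamma,C>0$ such that the weight
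\[
\omega=\exp\Big(Ky-\gamma t-\frac1\eps\int_0^t\Gamma\Big)
\]
has the following property. For small $\eps$ and every regular $w$ on $\R\times\R_-$ which vanishes for $t\notin[0,T_2]$,
\begin{equation}\label{eq:weight}
\|\omega w\|_{L^2}+\eps\|\omega\,\d_xw\|_{L^2}\le C\eps^{-1}\|\omega\,\mathbf Lw\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
We work in the variables $(t,y)$, and $\d_t$ is taken at fixed $y$. We put $h=\mathbf Lw$, $\ell=\d_yX$, $p_a=\eps\d_xu_a$, $g_a=\eps^2\d_{xx}u_a$ and $q_a=f'(u_a)-\d_tX$.

\noindent{\bf Step 1: the two systems.}
The vector $W=(w,w_1,w_2):=(w,\ \eps\d_xw,\ \eps^2\d_{xx}w+q_aw)$ satisfies
\begin{equation}\label{eq:Wsys}
\eps\d_yw=\ell w_1,\qquad \eps\d_yw_1=\ell(w_2-q_aw),\qquad \d_yw_2=-\d_t[\ell w]+\ell h .
\end{equation}
The last equation is the linearized balance of mass. We also have $\eps\d_yu_a=\ell p_a$, $\eps\d_yp_a=\ell g_a$ and $\d_yg_a=\ell(r-\d_tu_a-q_ap_a/\eps)$. It follows that $w_3:=u_aw_2+g_aw-p_aw_1$ satisfies the linearized balance of momentum,
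\[
\d_yw_3=-\d_t[\ell u_aw]+\ell(rw+u_ah).
\]
We define
\[
Y=\Big(-w_1,\ w,\ \frac1\eps\int_0^tw_2\,dt',\ \frac1\eps\int_0^tw_3\,dt'\Big).
\]
Integrating the two balance laws in time, we obtain the exact identities
\begin{equation}\label{eq:Ysys}
\begin{gathered}
\eps\d_yY=\ell\big(q_aY_2-\eps\d_tY_3,-Y_1,-Y_2,-u_aY_2\big)+\int_0^t\ell\,(0,0,h,rw+u_ah)\,dt',\\
p_aY_1+g_aY_2+u_a\,\eps\d_tY_3-\eps\d_tY_4=0 .
\end{gathered}
\end{equation}
This is~\eqref{eq:aug} together with the constraint $\cC Y=0$. At $y=0$ we have $w=w_1=0$ and $w_3=u_bw_2$. Hence
\begin{equation}\label{eq:Ybc}
Y_1=Y_2=0,\qquad Y_4=u_bY_3-\int_0^tu_b'Y_3\,dt'\qquad\text{at }y=0 .
\end{equation}

\noindent{\bf Step 2: the weight and the norms.}
We extend $Z$ smoothly from $[0,T_2]$ to all $t\in\R$, so that it is independent of $t$ for large $|t|$ and of $(t,y)$ for $y$ near $-\infty$. We keep its values and its boundary values close to the original ones. By Lemma~\ref{l:open}, they then form compact sets $\cK$ and $\cK_b$ as in Proposition~\ref{p:sym}. We apply that proposition with $\Gamma_\ast=1+\max\Gamma$. We extend the coefficients so that Proposition~\ref{p:wkb}(iii) still holds. This does not affect~\eqref{eq:Wsys} and~\eqref{eq:Ysys}, where they only multiply functions supported in $[0,T_2]$.

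From now on $W$, $w_3$, $Y$ and $h$ stand for their products with $\omega$. All symbols are evaluated at
\[
\theta=y/\eps,\qquad Z=Z(t,y),\qquad \lambda=i\sigma+\Gamma(t)+\eps\gamma .
\]
The weight turns $\eps\d_t$ into $\Op(\lambda)$, and $\eps\d_y$ into $\eps\d_y-\eps K$. It turns $\int_0^t$ into an operator of norm at most $1/\gamma$ on $L^2(\R_t)$. We write $\|\cdot\|$ for the norm of that space, and set
\[
\tilde W=\Op(\Delta)W,\qquad \cN(y)^2=\|Y\|^2+\|\tilde W\|^2 .
\]
Since $w\in H^1_tL^2_y\cap L^2_tH^3_y$, interpolation shows that $\tilde W$ and $Y$ belong to $H^1_yL^2_t$, and that $\Op(\Lambda)\tilde W\in L^2$. This justifies the computations below. The constants in them do not depend on $K,\gamma\in[1,1/\eps]$.

We have $\Op(\lambda)Y_3=w_2$ and $\Op(\lambda)Y_4=w_3$, and both have norm $O(\cN)$. These are the only components on which $\lambda$ acts in $A$ and $\cC$. Write $\hat A$ and $\hat\cC$ for the operators obtained by replacing $\lambda$ with $\Op(\lambda)$, acting first. By~\eqref{eq:Ysys} and Proposition~\ref{p:wkb},
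\begin{equation}\label{eq:Yop}
\eps\d_yY=\hat AY+\eps KY+O(\eps\cN+\|h\|),\qquad \hat\cC Y=O(\eps\cN).
\end{equation}
Similarly, \eqref{eq:Wsys} and the symbolic calculus give
\begin{equation}\label{eq:Wop}
\eps\d_y\tilde W=\Op(\tilde\ell\,\tilde G)\tilde W+\eps K\tilde W+O(\eps\cN+\|h\|),\qquad \tilde\ell:=\ell/\cL(Z)=1+O(\eps).
\end{equation}
We keep the factor $\tilde\ell$ because $\tilde G$ is unbounded.

Choose smooth real functions $\chi_0,\chi_1$ of $\lambda$ with $\chi_0^2+\chi_1^2=1$, supported in $\{|\lambda|<2\delta\}$ and $\{|\lambda|>\delta\}$ respectively. Put $\cN_0=\|\Op(\chi_0)Y\|$ and $\cN_1=\|\Op(\chi_1)\tilde W\|$. Since $W=(Y_2,-Y_1,\Op(\lambda)Y_3)$, we have $\|\Op(\chi_0)\tilde W\|\le C\cN_0+C\eps\cN$. Since $\lambda$ is elliptic on the support of $\chi_1$, we have $\|\Op(\chi_1)Y\|\le C\cN_1+C\eps\cN$. For small $\eps$ it follows that
\begin{equation}\label{eq:coer}
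\cN^2\le C(\cN_0^2+\cN_1^2).
\end{equation}

\noindent{\bf Step 3: control of the low frequencies.}
Let $Q_0(y)=(\chi_0^2S_0\cF Y,\cF Y)_{L^2}$. We differentiate it, using $\eps\d_yS_0=\d_\theta S_0+O(\eps)$ and~\eqref{eq:Yop}. We add the term $2\re(\chi_0^2\xi\,\cF\hat\cC Y,\cF Y)_{L^2}$, which is $O(\eps\cN^2)$. We then apply Lemma~\ref{l:wick}, first to the coefficients of $\hat A$ and $\hat\cC$ and next to $\Op(\lambda)$. This gives
\[
\eps Q_0'\geq\Big(\chi_0^2\big[\d_\theta S_0+2\re(S_0A+\xi\cC)+2\eps KS_0\big]\cF Y,\cF Y\Big)_{L^2}-C\eps\cN^2-C\cN\|h\| .
\]
By Proposition~\ref{p:sym}(a), the bracket is at least $\eps(c_0\gamma-CK)$. This is at least $\eps K$ if $\gamma/K$ is large. Hence
\begin{equation}\label{eq:Q0}
Q_0'\geq K\cN_0^2-C\cN^2-C\eps^{-1}\cN\|h\| .
\end{equation}

\noindent{\bf Step 4: control of the other frequencies.}
Let $Q_1(y)=(\Op(\chi_1^2S_1)\tilde W,\tilde W)_{L^2}$. By~\eqref{eq:Wop}, up to errors of the same size as in Step~3, $\eps Q_1'$ is the quadratic form with symbol
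\[
\chi_1^2\big[\d_\theta S_1+2\tilde\ell\re(S_1\tilde G)+2\eps KS_1\big]=\chi_1^2\,\tilde\ell\,\big[\d_\theta S_1+2\re(S_1\tilde G)+2\eps KS_1\big]+O(\eps).
\]
The last term is a symbol of order $0$. If $\gamma/K$ is large and $\eps K$ is small, Proposition~\ref{p:sym}(b) applies with $\kappa=\eps K$. The sharp G{\aa}rding inequality yields
\begin{equation}\label{eq:Q1}
Q_1'\geq c_0K\cN_1^2-C\cN^2-C\eps^{-1}\cN\|h\| .
\end{equation}

\noindent{\bf Step 5: conclusion.}
At $y=0$ we have $\theta=0$ and $\tilde W=w_2e_3$. By~\eqref{eq:Ybc}, with $u_b$ extended as the boundary value of $v$, we also have $Y=Y_3Y_b+O(\cN/\gamma)$. Proposition~\ref{p:sym}(c), Lemma~\ref{l:wick} and the G{\aa}rding inequality give
\[
Q_0(0)+Q_1(0)\le\big[-c_0(\cN_0^2+\cN_1^2)+C(\eps+\gamma^{-1})\cN^2\big]_{y=0}.
\]
We choose first $K$, then $\gamma$ large, and finally $\eps$ small. By~\eqref{eq:coer}, the boundary term is nonpositive, and the sum of~\eqref{eq:Q0} and~\eqref{eq:Q1} reads
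\[
(Q_0+Q_1)'\geq\cN^2-C\eps^{-2}\|h\|^2 .
\]
Integrating over $y<0$ proves~\eqref{eq:weight}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:lin}}
For $w\in D$ we have $\int w\,\d_{xxx}w=0$. Moreover $\d_xu_a=O(1/\eps)$ is supported in $[-L,0]$. Therefore
\begin{equation}\label{eq:rough}
\frac{d}{dt}\|w\|_{L^2}^2\le\frac{2C_1}{\eps}\|w\|^2_{L^2(-L,0)}+2\|w\|^2_{L^2}+\|h\|^2_{L^2}
\end{equation}
for some constant $C_1$. We choose $\Gamma$ with $\int_0^{T_1}\Gamma\geq C_1T_0$.

Assume first that $w(0)=0$. We set $b=h=0$ for $t>T^\ast$ and continue $w$ up to $T_0$ by solving the equation, see \S\ref{ss:local}. Let $\chi(t)$ equal $1$ for $t\le T_1$ and $0$ for $t\geq T_2$. We apply~\eqref{eq:weight} to $\chi w$, for which
\[
\mathbf L(\chi w)=h-\d_x[b\chi w]+\chi'w .
\]
The term containing $b$ is absorbed by the left-hand side of~\eqref{eq:weight}. By~\eqref{eq:rough}, $\|w(t)\|_{L^2}\le Ce^{C_1T_0/\eps}\|h\|_{L^2}$, while $\omega\le e^{-C_1T_0/\eps}$ on the support of $\chi'$. Hence $\|\omega\chi'w\|_{L^2}\le C\|h\|_{L^2}$. On $[0,T]\times[-L,0]$ the weight is bounded below, so
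\[
\|w\|_{L^2([0,T^\ast]\times[-L,0])}\le C\eps^{-1}\|h\|_{L^2}.
\]
We insert this in~\eqref{eq:rough} and obtain $\sup_{t\le T^\ast}\|w(t)\|_{L^2}\le C\eps^{-3/2}\|h\|_{L^2}$.

In general, \eqref{eq:rough} bounds $w$ on $[0,\eps]$ without loss. We multiply $w$ by a cutoff in $t/\eps$ which vanishes at $t=0$ and equals $1$ for $t\geq\eps$. This adds a source of norm at most $C\eps^{-1/2}(\|w(0)\|_{L^2}+\|h\|_{L^2})$, and we conclude by the previous case. \qed

\section{Well-posedness of~\eqref{eq:KdV} and proof of the main results}\label{s:wp}
The function $u^\eps=u_a+w$ solves~\eqref{eq:KdV} in the class~\eqref{eq:class} if and only if $w$ is regular and
\begin{equation}\label{eq:w}
\d_tw+\d_x[f(u_a+w)-f(u_a)]+\eps^2\d_{xxx}w=-r,\qquad w(0)=w_0:=u_{in}-u_a(0).
\end{equation}
Note that $w_0\in D$.

\subsection{Uniqueness and local existence}\label{ss:local}
In this subsection $\eps$ is fixed, and constants may depend on it. The difference of two regular solutions solves a linear equation $\d_tw+\d_x[aw]+\eps^2\d_{xxx}w=0$ with $\d_xa$ bounded. The $L^2$ estimate gives uniqueness.

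The operator $-\eps^2\d_{xxx}$ with domain $D$ is maximal dissipative. Indeed, it is skew-symmetric, and $1+\eps^2\nu^3$ has two roots with positive real part, which allows us to solve $w+\eps^2w'''=h$ in $D$. A perturbation $a\d_x+a_0$, with $a$ bounded and Lipschitz and $a_0$ bounded, preserves this property up to a shift. We use Kato's theorem~\cite[Ch.~5]{Pazy}: for a strongly $C^1$ family of such operators with a common domain $D$, data in $D$ and sources in $C^1_tL^2$ give a solution in $C^1_tL^2\cap C^0_tD$.

We start from $w^0\equiv w_0$ and define $w^{j+1}$, with initial value $w_0$, by
\[
\d_tw^{j+1}+f'(u_a+w^j)\d_xw^{j+1}+\eps^2\d_{xxx}w^{j+1}=-[f'(u_a+w^j)-f'(u_a)]\d_xu_a-r .
\]
Suppose that $\|\d_tw^j\|_{L^2}+\|w^j\|_{H^3}\le M_1$ on $[0,\tau]$. If $\tau$ is small, interpolation gives $\|w^j-w_0\|_{H^2}\le1$. Put $e(t)=1+\|w^{j+1}\|_{L^2}+\|\d_tw^{j+1}\|_{L^2}$. The equation gives $\|w^{j+1}\|_{H^3}\le Ce$. The $L^2$ estimates for $w^{j+1}$ and for its difference quotients in time give $e(t)\le C+C(M_1)\int_0^te$. Here $C$ depends on $\|w_0\|_{H^3}$ but not on $M_1$.

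The bound therefore propagates if $M_1$ is large and $\tau$ is small. For $\tau$ smaller still, the $L^2$ estimate shows that the sequence is contracting in $C^0_tL^2$. Its limit is a regular solution of~\eqref{eq:w}. The time $\tau$ depends on $w_0$ only through a bound for its $H^3$ norm, and the same argument works from any initial time. So the solution continues while that norm stays bounded. By interpolation it is continuous with values in $H^2$.

\subsection{Proof of Theorem~\ref{t:large}}
We take $n=21$ in Proposition~\ref{p:wkb} and argue by continuous induction. Suppose that $w$ exists on $[0,T^\ast]$, with $T^\ast\le T$, and that
\begin{equation}\label{eq:boot}
\|w(t)\|_{H^2}\le\eps^5\qquad\text{for }t\le T^\ast .
\end{equation}
This holds for small $T^\ast$. Equation~\eqref{eq:w} has the form required in Proposition~\ref{p:lin}, with
\[
b=\int_0^1[f'(u_a+sw)-f'(u_a)]\,ds,\qquad |b|+|\d_xb|\le C\eps^4 .
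\]
Hence $\|w\|_{L^2}\le C\eps^{19}$. Interpolating with~\eqref{eq:boot}, we get $\|w\|_{H^1}\le C\eps^{12}$.

The difference quotient $[w(t+s)-w(t)]/s$ solves an equation of the same form, with the same bound on $b$. Its source comes from the time dependence of $r$ and $u_a$. The second derivatives of $u_a$ are $O(\eps^{-2})$, so this source is bounded in $L^2$ by
\[
C\eps^{21}+C\eps^{-2}\sup_t\|w\|_{H^1}\le C\eps^{10}.
\]
The $L^2$ estimate for $w-w_0$ shows that $\limsup_{s\to0}\|w(s)-w_0\|_{L^2}/s\le C\eps^{20}$. Proposition~\ref{p:lin} now gives $\|\d_tw\|_{L^2}\le C\eps^8$, and~\eqref{eq:w} gives
\[
\|w(t)\|_{H^3}\le C\eps^6 .
\]
For small $\eps$ this improves~\eqref{eq:boot} and allows us to continue the solution. We can therefore take $T^\ast=T$.

Finally, Proposition~\ref{p:wkb}(iv) gives $y/\eps=\phi(t,x)/\eps+O(\eps)$ at $x=X(t,y)$. Together with Proposition~\ref{p:wkb}(iii) and the bound on $w$, this proves~\eqref{eq:main}. \qed

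\subsection{Proof of Theorem~\ref{t:main} and Corollary~\ref{c:weak}}
The initial values in~\eqref{eq:Wdata} are constant waves with $k^2=f'(u_{in})$. By~\eqref{eq:BF} they satisfy (S1). By Lemma~\ref{l:open}, all the waves in a neighborhood of this compact set are boundary stable. The data are compatible to all orders by~\eqref{eq:data}. The result recalled in \S\ref{s:mod} gives a smooth solution of~\eqref{eq:A} on some interval $[0,T_0]$, with values in that neighborhood.

We return to the variable $x$ through $X_0=\int_0^y\cL(Z)\,dy'$. By~\eqref{eq:Wy} and the condition $c|_{y=0}=0$, we have $\d_tX_0=c$. We thus obtain a smooth solution of~\eqref{eq:Whitham}--\eqref{eq:Wdata}, and Theorem~\ref{t:large} applies. This proves Theorem~\ref{t:main}.

The weak convergence in Corollary~\ref{c:weak} follows from~\eqref{eq:main}, because $\d_x\phi>0$. If every $Z(t,x)$ were a constant wave, the second equation in~\eqref{eq:Whitham} would show that $v$ is the smooth solution of~\eqref{eq:burg}. Then $u_b=u(\cdot,0)$. If there is a mismatch, $Z$ is therefore nonconstant on a nonempty open set. There $\av{U^2}>\av U^2$, which rules out strong convergence.

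Suppose that $\av U$ solves the conservation law. Then by~\eqref{eq:Whitham} the function $\av{f(U)}-f(\av U)$ does not depend on $x$. It vanishes near $-\infty$, and so it vanishes everywhere. If $f''\neq0$, this contradicts the strict Jensen inequality. \qed

\appendix
\section{Proof of Lemma~\ref{l:small}}\label{a:small}
\noindent{\bf Step 1: the characteristic speeds.}
Let $u_\ast(m,c)$ be the equilibrium near the given constant wave, and let $\mu_\ast$ be the value of $\mu$ there. Put $k_\ast^2=f'(u_\ast)-c$ and $\eta=\mu-\mu_\ast$. By the Morse lemma there is a smooth substitution $u=\psi(s,m,c)$ such that $\eta=(s^2+p^2)/2$. With the derivatives of $f$ taken at $u_\ast$,
\[
\psi=u_\ast+\frac{s}{k_\ast}-\frac{f''}{6k_\ast^4}s^2+\frac{5f''^2-3k_\ast^2f'''}{72k_\ast^7}s^3+O(s^4).
\]
For every smooth function $\Psi$ we have
\begin{equation}\label{eq:period}
\cL\av{\Psi(U)}=\frac1{2\pi}\int_0^{2\pi}\big[\Psi(\psi)\,\d_s\psi\big](s\cos\varphi+p\sin\varphi)\,d\varphi .
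\end{equation}
This is a smooth function of $V$. It is radial in $(s,p)$, so it is also a smooth function of $(\eta,m,c)$. Up to terms $O(\eta^2)$ we find
\[
\cL=\frac1{k_\ast}+\cL_1\eta,\qquad \cL\av{U-u_\ast}=-\frac{f''\eta}{2k_\ast^5},\qquad \cL\av{(U-u_\ast)^2}=\frac{\eta}{k_\ast^3},
\]
where $\cL_1=(5f''^2-3k_\ast^2f''')/(24k_\ast^7)$.

We have $k_\ast^2du_\ast=dm+u_\ast dc$ and $d\mu_\ast=-u_\ast dm-u_\ast^2dc/2$. So~\eqref{eq:Wy} is equivalent to
\begin{gather*}
\d_y\eta=\tfrac12\d_t\big[\cL\av{(U-u_\ast)^2}\big]+\cL\av{U-u_\ast}\d_tu_\ast,\\
k_\ast^2\d_yu_\ast=-\d_t\big[\cL\av{U-u_\ast}\big]-\cL\,\d_tu_\ast,\qquad \d_yc=\d_t\cL .
\end{gather*}
For $\eta>0$, the matrix of $\cA$ in the coordinates $(\eta,u_\ast,c)$ is therefore
\begin{equation}\label{eq:Amat}
\begin{pmatrix}
1/(2k_\ast^3)&0&3\eta/(4k_\ast^5)\\
f''/(2k_\ast^7)&-1/k_\ast^3&0\\
\cL_1&-f''/(2k_\ast^3)&1/(2k_\ast^3)
\end{pmatrix},
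\end{equation}
up to $O(\eta^2)$ in the upper right entry and $O(\eta)$ in the others. One eigenvalue is $-1/k_\ast^3+O(\eta)$. Expanding the determinant, we see that the other two are $1/(2k_\ast^3)\pm\sqrt{\mathcal I\eta}+O(\eta)$, provided that
\begin{equation}\label{eq:split}
\mathcal I:=\frac{3}{4k_\ast^5}\Big(\cL_1-\frac{f''^2}{6k_\ast^7}\Big)=\frac{f''^2-3k_\ast^2f'''}{32k_\ast^{12}}
\end{equation}
is not zero. By (S1), $\mathcal I>0$.

\noindent{\bf Step 2: the symmetries.}
Let $z_1+iz_2=\av{e^{-i\theta}\,u\circ\Phi_\theta}$. To first order this equals $(u-u_\ast-ip/k_\ast)/2$, so $(z_1,z_2,m,c)$ are local coordinates on $\mathcal O$. In them $\Phi_\theta$ is the rotation by $\theta$ and $\cR$ is $z_2\mapsto-z_2$. The waves are the points with $z_2=0$. We put $z=z_1$, so that $\eta=2k_\ast^2z^2+O(z^4)$ on the waves.

At $z=0$ the matrix $\bar B$ commutes with the rotations and with $\cR$. It is thus a scalar on the $(z_1,z_2)$-plane, and it preserves the tangent plane to the equilibria. On that tangent plane it is the lower right $2\times2$ block of~\eqref{eq:Amat}. By continuity of the spectrum of $\cA$, the scalar is $1/(2k_\ast^3)$. This gives the value of $b_0$. It also shows that $k_\ast^2du_\ast=dm+v\,dc$ is a left eigenvector for $b_-=-1/k_\ast^3$.

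Near $z=0$ the forms $dz_1,dz_2,dc$ are coordinates on the spectral subspace of the eigenvalues close to $1/(2k_\ast^3)$. Consider the matrix of $\bar B$ in these coordinates at a wave. Invariance under $\cR$ decouples the second coordinate. Invariance under $\Phi_\pi$ shows that the diagonal entries are even in $z$, and that the entries $(1,3)$ and $(3,1)$ are odd. We write the latter as $\beta_1z$ and $\beta_2z$, with $\beta_1,\beta_2$ smooth. Comparison with Step~1 gives $\beta_1\beta_2=2k_\ast^2\mathcal I>0$ at $z=0$. A smooth rescaling of the third basis vector makes $\beta_1=\beta_2$. We complete the basis with an eigenvector for $b_-$. At $z=0$ the matrix $\cX'$ is the generator of the rotations, which is $0\oplus J$. \qed

\section{Proof of Lemma~\ref{l:wick}}\label{a:wick}
Let $\cF_1$ be defined as $\cF$, with the additional factor $s-t$ under the integral. Integration by parts gives $\cF\Op(\sigma)=\sigma\cF-i\cF_1$. If $a=a(t)$, Taylor's formula and Plancherel's theorem in $\sigma$ give $\cF a=a\cF+a'\cF_1+O(\eps)$ in the operator norm. For scalar $Y$ and $Y'$, differentiation of the kernels yields
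\[
\cF_1Y\ \overline{\cF Y'}=\frac\eps2(\d_t+i\d_\sigma)\big[\cF Y\ \overline{\cF Y'}\big].
\]
We integrate by parts in $(t,\sigma)$. The derivative falls on the Lipschitz function $S$ or $Sa'$, and the claim follows because $\cF$ is an isometry. \qed

\section{Proof of Proposition~\ref{p:KdV}}\label{a:KdV}
Constant waves are covered by Lemma~\ref{l:open}. Let $Z$ be nonconstant, and regard $U$ as a function of $x=\theta/k$. Then
\[
(U')^2=R(U),\qquad R(s)=2\mu+2ms+cs^2-2s^3=-2(s-a_1)(s-a_2)(s-a_3),
\]
with $a_1<a_2<a_3$ and $a_2\le U\le a_3$. We use three known facts.
\begin{itemize}
\item System~\eqref{eq:Whitham} has the Riemann invariants $c/2-a_j$, with the speeds $c-R'(a_j)/(\av U-a_j)$, see~\cite{Whitham}.
\item Cnoidal waves are spectrally stable~\cite{BD}, which is the first part of (S2).
\item The product of the values of $U-a_1$ at two points half a period apart is $(a_2-a_1)(a_3-a_1)$. This is the half-period identity for the Jacobi function $\operatorname{dn}$.
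\end{itemize}

\noindent{\bf Step 1: an inequality, and the conditions on~\eqref{eq:Whitham}.}
Let $-\sigma_\ast^2/4$ be the minimum of $R$ on $[a_1,a_2]$, with $\sigma_\ast>0$. For $0\le\sigma<\sigma_\ast$, the equation $R(s)=-\sigma^2/4$ has roots $a_1\le s_1<s_2\le a_2$ and $s_3\ge a_3$. Put $d_j=s_j-s_1$.

As a function of $s_1$, the quantity $s_1+\sqrt{d_2d_3}=s_1+\sqrt{-R'(s_1)/2}$ has derivative $1-(d_2+d_3)/\sqrt{d_2d_3}<0$. At $s_1=a_1$ it is at most $\av U$, by the third fact above. Hence $\av U-s_1\geq\sqrt{d_2d_3}>2d_2d_3/(d_2+d_3)$. As $\av U<s_3$, this can be rewritten as
\begin{equation}\label{eq:order}
\frac{\av U-s_2}{R'(s_2)}>\frac{\av U-s_3}{R'(s_3)}>0 .
\end{equation}
For $\sigma=0$ we obtain (S1), since $R'(a_1)<0$. The largest speed carries the invariant $c/2-a_1$. At fixed $v$ and $c$ we have $\d_ma_1=2(v-a_1)/R'(a_1)\ne0$, which is the second part of (S3).

\noindent{\bf Step 2: the Floquet multipliers.}
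Let $R(s)=\lambda^2/4$ with $s\notin[a_2,a_3]$. Taylor's formula for the cubic $R$ shows that
\[
\Psi=(U-s)\exp\Big(\frac\lambda2\int_0^x\frac{dx'}{U-s}\Big)
\]
solves $\Psi'''+q\Psi'=\lambda\Psi$. The quantity $\Psi''W_1-\Psi'W_2+\Psi W_3$ is then constant along the solutions of~\eqref{eq:G}. So $(\Psi'',-\Psi',\Psi)(0)$ is a left eigenvector of $N$, with eigenvalue
\[
\varrho(s)=\exp\big(-\pi\lambda\cL\av{(U-s)^{-1}}\big).
\]

For $\lambda>0$, take the root $s<a_1$. The critical values of $R$ are real, so this root continues analytically to $\re\lambda>0$, and continuously to $i\R\setminus\{0\}$. It avoids $[a_2,a_3]$, where $R\geq0$. We have $|\varrho(s)|<1$ for $\lambda>0$, and hence for all $\re\lambda>0$ by spectral stability. The left eigenvector therefore vanishes on $E$, also in the limit $\re\lambda\to0$. Its value on $e_3$ is $v-s\neq0$. This gives the first part of (S3).

\noindent{\bf Step 3: the imaginary axis.}
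By conjugation we may take $\lambda=i\sigma$ with $\sigma>0$. For real $s$ we have $\varrho(s)=e^{2\pi i\vartheta(s)}$, where
\[
\vartheta(s)=-\cL\sqrt{-R(s)}\,\av{(U-s)^{-1}},\qquad \vartheta'(s)=\frac{\cL\,(s-\av U)}{\sqrt{-R(s)}} .
\]
The formula for $\vartheta'$ expresses that the derivative of $U'/(U-s)$ has zero mean. Expanding $U$ near its extrema gives $\vartheta(a_2-)=-1$ and $\vartheta(a_3+)=1$. Thus $\vartheta$ decreases from $0$ to $-1$ on $]a_1,a_2[$, and increases from $1$ on $]a_3,+\infty[$.

The functions $\vartheta_j=\vartheta(s_j)$ satisfy $d\vartheta_j/d\sigma=\cL(\av U-s_j)/R'(s_j)\neq0$. By~\eqref{eq:order}, $\vartheta_3-\vartheta_2$ decreases strictly from $2$. Therefore
\[
-1<\vartheta_2\le\vartheta_1<0,\qquad 1<\vartheta_3-\vartheta_1\le\vartheta_3-\vartheta_2<2\qquad\text{for }0<\sigma\le\sigma_\ast ,
\]
with equalities only at $\sigma_\ast$.

For $\sigma<\sigma_\ast$ the three eigenvalues are distinct and have nonzero derivatives. At $\sigma_\ast$ exactly two of them merge, at a value $e^{2\pi i\vartheta_\ast}$. Since $\vartheta'\ne0$ and the minimum of $R$ is nondegenerate, $(\vartheta_1-\vartheta_\ast)(\vartheta_2-\vartheta_\ast)$ has a simple zero at $\sigma_\ast$. Hence $\d_\lambda\det(N-e^{2\pi i\vartheta_\ast})\neq0$. For $\sigma>\sigma_\ast$ the roots $s_1$ and $s_2$ are not real, so $\im\av{(U-s_1)^{-1}}\neq0$ and $|\varrho(s_1)|\ne1$. By~\eqref{eq:symm}, the only eigenvalue of modulus one is then $\varrho(s_3)$. For $\sigma\geq\sigma_\ast$ this eigenvalue is simple and has nonzero derivative. This proves (S2). \qed

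\end{document}
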